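\documentclass{article}
\usepackage{geometry,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\sB}{\mathsf{B}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title{Limit law for the maximum of the Discrete Gaussian model\\ at high temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}
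\maketitle

\begin{abstract}
We consider the integer-valued Gaussian free field in a two-dimensional box at
high temperature. Using the optimal drift of a stochastic control problem, we
couple it to a real-valued free field with renormalized temperature, so that
the difference is of order one at all near-maximal points. It follows that the
maximum has the centering of that free field, and that its law is
asymptotically a randomly shifted Gumbel law rounded to the integers.
\end{abstract}

\noindent\textbf{A.M.S. subject classification:} 60G70, 82B41 (Primary); 60H30, 82B28

\noindent\textbf{Keywords:} Discrete Gaussian model, log-correlated fields,
extreme values, stochastic control, Polchinski equation

\tableofcontents

\section{Introduction}

This paper is about the highest point of the \emph{Discrete Gaussian model}
(DG), the probability measure
\begin{equation}\label{eq:DG}
  \nu_{\beta,N}(\sigma)\propto\exp\Big(-\frac\beta2\sum_{x\sim y}(\sigma(x)-\sigma(y))^2\Big),
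  \qquad \sigma\in\Z^{\Lambda},\quad \Lambda=(0,N)^2\cap\Z^2 .
\end{equation}
Here $\sigma=0$ outside $\Lambda$ and each edge of $\Z^2$ is counted once. With
real instead of integer heights, \eqref{eq:DG} is the Gaussian free field (GFF),
whose centered maximum converges to a randomly shifted Gumbel law
\cite{BDZ,BL1,BL2}. Our aim is the corresponding result for \eqref{eq:DG} when
$\beta$ is small.

For large $\beta$ the surface is flat and its maximum is of order
$\sqrt{\log N\log\log N}$ \cite{LMS}. Fr\"ohlich and Spencer \cite{FS} proved
that it is rough for small $\beta$. In that regime Bauerschmidt, Park and
Rodriguez \cite{BPR} showed, on the torus and in infinite volume, that the
scaling limit is a free field with a renormalized temperature; see also
\cite{Park}. The preprint \cite{OAI} obtains Gaussian scaling limits in the whole
rough phase.

A scaling limit does not determine the maximum, which depends on large
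deviations at every scale. Wirth \cite{Wirth} proved that for small $\beta$ the
maximum is of order $\log N$. Garban and Sep\'ulveda \cite{GS} gave an upper
bound whose constant is strictly smaller than that of the GFF at the same
temperature. A limit law was found by Biskup and Huang \cite{BiHu} for the
hierarchical version of the model. On $\Z^2$, to our knowledge, even the
convergence of $\max\sigma/\log N$ was open. We prove the following.

\begin{theorem}\label{thm:main}
There is $\beta_0>0$ such that for every $\beta\in(0,\beta_0]$ there are
$\beta_*,c_*\in(0,\infty)$ with the following property. If
\[
  \mathfrak m_N:=\frac1{\sqrt{2\pi\beta_*}}\Big(2\log N-\frac34\log\log N\Big),
\]
then
\[
  \lim_{N\to\infty}\ \sup_{n\in\Z}\ \Big|\nu_{\beta,N}\big(\max_\Lambda\sigma\leqslant n\big)
  -\E\exp\Big(-c_*\,\mathsf Z\,e^{-\sqrt{8\pi\beta_*}\,(n-\mathfrak m_N)}\Big)\Big|=0 .
\]
Here $\mathsf Z\in(0,\infty)$ is the random variable that governs the maximum of
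the GFF in the square (see Theorem~\ref{thm:gff}). Moreover $\beta_*/\beta\to1$
as $\beta\to0$.
\end{theorem}

In particular $\max\sigma-\lfloor\mathfrak m_N\rfloor$ converges in law along
every sequence on which the fractional part of $\mathfrak m_N$ converges.

The laws of the DG and of the GFF are mutually singular. That they nevertheless
have the same extremal behaviour is explained by a coupling. Put
$\delta:=1/32$, $\kappa:=\delta/20$ and
$\Lambda^\circ:=\{x\in\Lambda:\dist(x,\partial\Lambda)\geqslant N^{1-\kappa/4}\}$.

\begin{theorem}\label{thm:coupling}
For $\beta\leqslant\beta_0$ and every $N$ there is a coupling of
$\sigma\sim\nu_{\beta,N}$ with a centered Gaussian field $\mathfrak h$ of
covariance $(-\beta_*\Delta_\Lambda)^{-1}$ such that, for every $u>0$,
\begin{gather*}
  \lim_{v\to\infty}\limsup_{N\to\infty}\ \sup_{x\in\Lambda^\circ}\PP\big(|\sigma(x)-\mathfrak h(x)|>v\big)=0,\\
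  \lim_{v\to\infty}\limsup_{N\to\infty}\ \PP\big(\exists x\in\Lambda:\
  \sigma(x)\vee\mathfrak h(x)\geqslant\mathfrak m_N-u,\ |\sigma(x)-\mathfrak h(x)|>v\big)=0 .
\end{gather*}
\end{theorem}

The strategy comes from the work of Barashkov, De Vecchi and Zachhuber
\cite{BDVZ} on the Anderson free field. They use the Bou\'e--Dupuis formula
\cite{BD,BG} to realize a singular measure as a GFF plus a drift, built scale by
scale. They subtract an explicit part of the drift, bound the remainder, and
then read off properties of the singular measure from those of the GFF. In our
case the explicit part is linear, and it turns $\beta$ into $\beta_*$. Couplings
of this type were first applied to maxima in \cite{BH} and then in \cite{BGH},
for continuum fields that are Gaussian at small scales. The DG is far from
Gaussian at small scales, as are the convex gradient fields studied in
\cite{SWZ}, and it is not convex.

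The main estimate is Theorem~\ref{thm:RG}. It bounds the second and third
derivatives of the value function uniformly in the field, so that no cluster
expansion is needed. Bounds uniform in the field were used for hierarchical
models in \cite{BB}, and for the ultraviolet problem of the sine-Gordon model in
\cite{Radu}. The two mechanisms behind our estimate, the averaging of periodic
terms and the gain from spatial differences, are classical; see \cite{DH,BPR}.

\begin{remark}
The threshold $\beta_0$ is an absolute constant which we do not compute. The
proof does not cover the whole rough phase.
\end{remark}

Section~\ref{sec:prel} collects facts on lattice Gaussian measures and on the
extrema of the GFF. In Section~\ref{sec:coupling} we estimate the optimal drift
and construct the coupling. Section~\ref{sec:local} controls the coupling at the
extremal points and proves Theorem~\ref{thm:coupling}.
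Theorem~\ref{thm:main} is proved in Section~\ref{sec:limit}.
Appendix~\ref{app} lists standard bounds on kernels and local norms.

\medskip\noindent\textbf{Notation:} We write $(\cdot,\cdot)$ and $\|\cdot\|$ for
the $\ell^2$ product and norm, $|x-y|$ for the supremum distance, $\sB(x,r)$ for
its balls, $\nabla$ for the lattice gradient, and $\cL:=-\Delta=\nabla^*\nabla$.
Primes denote derivatives with respect to the field. Matrices are identified
with bilinear forms. The constants $C,\gamma>0$ and those implicit in
$\lesssim$ may change from line to line, and are absolute unless a dependence is
indicated. A quantity is \emph{negligible} if it is $O_{\beta,j}(N^{-j})$ for
every $j$. We always take $N$ large, depending on $\beta$.

\section{Preliminaries}\label{sec:prel}

\subsection{Lattice Gaussian measures}

Let $\omega:=\sqrt\beta\leqslant1$. The field $\varphi:=\omega\sigma$ has weight
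$\exp(-\frac12(\varphi,\cL\varphi))$ on $(\omega\Z)^\Lambda$. Let $D$ be either a
square with zero boundary condition or a torus $\T=(\Z/M\Z)^2$. We add a
superscript $D$ when needed. For $t>0$ put
\[
  K_t:=(1+t\cL)^{-1},\qquad C_t:=tK_t=(\cL+1/t)^{-1},\qquad \dot C_t=K_t^2 .
\]
For $c\in\R^D$ define
\[
  e^{-V_t(c)}:=\det(2\pi C_t)^{-1/2}\sum_{\varphi\in(\omega\Z)^D}
  \exp\Big(-\frac12\big(\varphi-c,C_t^{-1}(\varphi-c)\big)\Big),
\]
and let $\mu_{t,c}$ be the probability measure proportional to the summand.
Tilting $\mu_{t,c}$ by $e^{(f,\varphi)}$ gives $\mu_{t,c+C_tf}$, and
\begin{equation}\label{eq:moments}
  \E_{\mu_{t,c}}\varphi=c-C_tV_t'(c),\qquad \Cov_{\mu_{t,c}}=C_t-C_tV_t''(c)C_t .
\end{equation}
The function $V_t$ is smooth, even and $\omega$-periodic in every coordinate.

\begin{lemma}\label{lem:apriori}
Let $t\geqslant1$.
\begin{enumerate}
\item[a)] $\|V_t'(c)\|_\infty\leqslant5\omega$.
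\item[b)] $\E_{\mu_{t,0}}e^{(f,\varphi)}\leqslant e^{(f,C_tf)/2}$. On $\Lambda$ this
includes $t=\infty$, which is the DG.
\item[c)] $(V_t'(c),C_tV_t'(c))\leqslant9\,(c,C_t^{-1}c)$.
\end{enumerate}
\end{lemma}

\begin{proof}
a) As a function of $c(x)$, $\partial_xV_t$ is periodic with mean zero. By
\eqref{eq:moments} its derivative is at most $C_t^{-1}(x,x)\leqslant5$.

b) This is the Gaussian domination of \cite{FP}. The Fourier coefficients of
$e^{-V_t}$ are positive, so $V_t\geqslant V_t(0)$, and the left side equals
$\exp(\frac12(f,C_tf)+V_t(0)-V_t(C_tf))$.

c) Let $G\geqslant0$ be the logarithm of the left side of b), let $m$ be the mean
of $\mu_{t,c}$, and put $|f|_*^2=(f,C_t^{-1}f)$. Since $G$ is convex and
$G'(C_t^{-1}c)=m$, we have
$\frac12|m|_*^2\geqslant G(C_t^{-1}m)\geqslant|m|_*^2-|m|_*|c|_*$. Hence
$|c-m|_*\leqslant3|c|_*$.
\end{proof}

For a square $D$ and $\xi:\partial D\to\R$, let $\mu^{D,\xi}_{t,c}$ be the law on
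$(\omega\Z)^D$ with weight $\exp(-\frac12\|\nabla\psi\|^2-\frac1{2t}\|\psi\|^2)$,
where $\psi=\varphi-c$ on $D$ and $\psi=\xi$ on $\partial D$. Thus
$\mu^{D,0}_{t,c}=\mu^D_{t,c}$, and these measures are the conditional laws in $D$
of $\mu_{t,c}$ on any larger domain. The interaction is ferromagnetic, so all of
them increase stochastically with $\xi$ and under tilts with $f\geqslant0$
\cite{Holley}.

\subsection{Extrema of the Gaussian free field}

For $a>0$ let $h$ be the centered Gaussian field on $\Lambda$ with covariance
$(a\cL)^{-1}$. Put
\[
  m_N:=(2\pi a)^{-1/2}\big(2\log N-\tfrac34\log\log N\big),\qquad\alpha:=\sqrt{8\pi a}.
\]
We call $x$ a \emph{peak} if it maximizes $h$ on $\sB(x,\sqrt N)$.

\begin{theorem}\label{thm:gff}
The following hold for every $v\in\R$.
\begin{enumerate}
\item $\sup_N\E|\max h-m_N|<\infty$.
\item $\displaystyle\lim_{\rho\to\infty}\limsup_{N\to\infty}\PP\big(\exists x,y:\
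h(x)\wedge h(y)\geqslant m_N-v,\ \rho<|x-y|<N/\rho\big)=0$.
\item The finite point process formed by the pairs
$(h(x)-m_N,\,h(x)-h(x+\cdot))$, where $x$ is a peak with $h(x)\geqslant m_N-v$,
converges in law. The limit is a Poisson process on
$[-v,\infty)\times\R^{\Z^2}$ (product topology) with random intensity
$\mathsf Z\,\alpha e^{-\alpha s}\dd s\otimes\pi_a$. Here $\pi_a$ is a
deterministic probability measure, $0<\mathsf Z<\infty$ a.s., and the law of
$\mathsf Z$ does not depend on $a$.
\end{enumerate}
\end{theorem}

\begin{proof}
After rescaling $h$, the first point is in \cite{BZ} (see also Lecture 8 of
\cite{Biskup}), the second is Theorem 1.1 of \cite{DZ}, and the third is the main
theorem of \cite{BL1} together with Theorem 2.1 of \cite{BL2}.
\end{proof}

\section{A coupling between GFF and DG}\label{sec:coupling}

\subsection{Variational formulation and the optimal drift}\label{sec:variational}

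For $s<t$, $e^{-V_t}$ is the convolution of $e^{-V_s}$ with the Gaussian measure
of covariance $C_t-C_s$. Let $W$ be a Brownian motion in $\R^D$, run in the
direction of decreasing $t$. The Bou\'e--Dupuis formula reads
\[
  V_t(c)=\inf_u\E\Big[V_s\Big(c+\int_s^tK_r(\dd W_r+u_r\dd r)\Big)+\frac12\int_s^t\|u_r\|^2\dd r\Big].
\]
The value function solves the Polchinski equation
$\partial_tV=\frac12\Tr(\dot CV'')-\frac12(V',\dot CV')$. The optimal drift is
$u_r=-K_rV_r'(\Phi_r)$, where
\begin{equation}\label{eq:SDE}
  \Phi_s=\Phi_t+\int_s^tK_r\dd W_r-\int_s^t\dot C_rV_r'(\Phi_r)\dd r .
\end{equation}
Let $\cG_tF=\frac12\Tr(\dot C_tF'')-(\dot C_tV_t',F')$ be the generator of
\eqref{eq:SDE}. Differentiating the Polchinski equation gives
\begin{equation}\label{eq:flow}
  (\partial_t-\cG)V'=0,\qquad(\partial_t-\cG)V''=-V''\dot CV'',\qquad
  (\partial_t-\cG)V'''=-V'''\star\dot CV'',
\end{equation}
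where $(\Theta\star A)(f_1,f_2,f_3):=\Theta(Af_1,f_2,f_3)+\Theta(f_1,Af_2,f_3)+\Theta(f_1,f_2,Af_3)$.
For a smooth periodic $F$ and $\Phi_t=c$, It\^o's formula gives
\begin{equation}\label{eq:ito}
  F_t(c)=\E F_s(\Phi_s)+\int_s^t\E\big[(\partial_r-\cG_r)F_r(\Phi_r)\big]\dd r .
\end{equation}

On $\Lambda$ the process \eqref{eq:SDE} has a simple realization, known as
stochastic localization; see \cite{BBD}. Let $\varphi$ be the DG, let $B$ be an
independent standard Brownian motion in $\R^\Lambda$, and put
$\Phi_t=K_t(\varphi+B_t)$. By Bayes' formula, the law of $\varphi$ given
$(\Phi_r)_{r\geqslant t}$ is $\mu_{t,\Phi_t}$. In the time variable $1/t$, the
process $(\varphi+B_t)/t$ is a Brownian motion with drift $\varphi$. The
innovation theorem \cite[Chapter 7]{LS} and \eqref{eq:moments} then give
\eqref{eq:SDE}.

The same applies to the GFF $h$ with $a=1+b$, $|b|\leqslant\frac12$. The process
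$\bar\Phi_t:=K_t(h+B_t)$ solves \eqref{eq:SDE} with $V_t'(c)$ replaced by
$\bar Q_tc$, where
\begin{equation}\label{eq:Qbar}
  \bar Q_t:=\frac{b\cL}{1+b\cL C_t}=\frac ba\cL+\frac{b^2}{a^2t}(1-K_{at}),
  \qquad\partial_t\bar Q=-\bar Q\dot C\bar Q .
\end{equation}
By Girsanov's theorem, the relative entropy of the two laws at time $T$ satisfies
\begin{equation}\label{eq:entropy}
  \operatorname{Ent}(\Phi_T\,|\,\bar\Phi_T)\leqslant\frac12\int_T^\infty
  \E\big\|K_t\big(V_t'(\Phi_t)-\bar Q_t\Phi_t\big)\big\|^2\dd t .
\end{equation}
Our task is to choose $b$ so that $V_t'(c)-\bar Q_tc$ is small. In
Sections~\ref{sec:analytic}--\ref{sec:stiffness} we work on a large torus $\T$,
where constants are annihilated by $\cL$. All bounds are uniform in its side $M$.

\subsection{Analytical estimates}\label{sec:analytic}

\begin{definition}
For $t\geqslant1$ and $q\in\{2,4\}$ let
\[
  \|f\|_{t,x,q}:=\Big(\frac1t\sum_{y\in\sB(x,2\sqrt t)}\big(|f(y)|+\sqrt t\,|\nabla f(y)|\big)^q\Big)^{1/q},
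  \qquad w_t(x_1,\dots,x_n):=\exp\sqrt{\frac{\diam\{x_i\}}{\sqrt t}} .
\]
A \emph{$q$-atom at $x$} (at scale $t$) is a function supported in
$\sB(x,\sqrt t)$ with $\|f\|_{t,x,q}\leqslant1$. For a bilinear form $H$ and a
symmetric trilinear form $\Theta$ let
\[
  \|H\|_t:=\sup w_t(x_1,x_2)|H(f_1,f_2)|,\qquad
  \|\Theta\|_t:=\sup w_t(x_1,x_2,x_3)|\Theta(f_1,f_2,f_3)| .
\]
The suprema run over all $x_i$ and all $q_i$-atoms $f_i$ at $x_i$, with
$(q_i)=(2,2)$ and $(q_i)=(2,4,4)$ respectively.
\end{definition}

Fix a maximal $\frac14\sqrt t$-separated set $\cN_t\subset\T$ and a partition of
unity $(\chi_z)_{z\in\cN_t}$, with $\chi_z$ supported in $\sB(z,\sqrt t)$ and
$|\nabla\chi_z|\lesssim t^{-1/2}$. Inserting it in every argument gives, for
arbitrary $f_i$,
\begin{equation}\label{eq:expand}
  |\Theta(f_1,f_2,f_3)|\lesssim\|\Theta\|_t\sum_{z\in\cN_t^3}w_t(z)^{-1}\prod_i\|f_i\|_{t,z_i,q_i},
\end{equation}
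and similarly for $H$. In particular $|H(f,f)|\lesssim\|H\|_t\,(f,C_t^{-1}f)$.

Let $L\geqslant2$ and $s\leqslant r\leqslant Ls$. Then \eqref{eq:expand} shows
$\|\cdot\|_r\lesssim_L\|\cdot\|_s$. Suppose that $|(u,f)|\leqslant U(z)$ for all
$4$-atoms $f$ at $z$ at scale $s$. Testing $u$ against $\dot C_r(y,\cdot)$ and its
gradient, and using \eqref{eq:Cdot}, we get
\begin{equation}\label{eq:smooth}
  |\dot C_ru(y)|+\sqrt s\,|\nabla\dot C_ru(y)|\lesssim_L\frac1s\sum_{z\in\cN_s}w_s(y,z)^{-1}U(z).
\end{equation}
Together with \eqref{eq:conv} this yields
\begin{equation}\label{eq:products}
  \|H\dot C_r\tilde H\|_s\lesssim_Ls^{-1}\|H\|_s\|\tilde H\|_s,\qquad
  \|\Theta\star\dot C_rH\|_s\lesssim_Ls^{-1}\|\Theta\|_s\|H\|_s .
\end{equation}

We first separate the part of a symmetric bilinear form that acts on constants.
With $f_z$ the mean of $f$ on $\sB(z,\sqrt t)$, put
\[
  (\Pi_tH)(f,g):=\sum_{z\in\cN_t}\big[f_zH(1,\chi_zg)+g_zH(1,\chi_zf)-f_zg_zH(1,\chi_z)\big].
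\]
This form depends only on $H(1,\cdot)$, and $(\Pi_tH)(1,\cdot)=H(1,\cdot)$.

\begin{lemma}\label{lem:neutral}
We have $\|\Pi_tH\|_t\lesssim\sup|H(1,g)|\lesssim\|H\|_t$, where $g$ runs over
$2$-atoms. As quadratic forms, $\pm(H-\Pi_tH)\leqslant C\|H\|_t\,\cL$.
\end{lemma}

\begin{proof}
The first claim holds because $\Pi_tH$ has range $2\sqrt t$. For the second we may
therefore assume $H(1,\cdot)=0$. Write $g=\sum_zg_z\chi_z+\sum_zr_z$ with
$r_z=\chi_z(g-g_z)$. Then
\[
  H(g,g)=\sum_{z,z'}\Big[H(r_z,r_{z'})+2H(r_z,\chi_{z'})(g_{z'}-g_z)
  -\tfrac12H(\chi_z,\chi_{z'})(g_{z'}-g_z)^2\Big].
\]
Let $n=3+|z-z'|/\sqrt t$. By Poincar\'e's inequality, $\|r_z\|_{t,z,2}$,
$\|r_{z'}\|_{t,z',2}$ and $|g_z-g_{z'}|$ are all at most
$Cn\|\nabla g\|_{\ell^2(\sB(z,n\sqrt t))}$. The weight absorbs every power of $n$,
so the sum is $O(\|H\|_t\|\nabla g\|^2)$.
\end{proof}

A trilinear form that almost annihilates constants becomes smaller at the next
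scale.

\begin{lemma}\label{lem:contraction}
Let $L$ be large and $t=Ls$. Suppose that $\|\Theta\|_s\leqslant1$ and that
\[
  |\Theta(f_1,f_2,1)|\leqslant\eta\,w_s(x_1,x_2)^{-1/2}
\]
for every $2$-atom $f_1$ at $x_1$ and $4$-atom $f_2$ at $x_2$, at scale $s$. Then
$\|\Theta\|_t\leqslant CL^{-1/2}+C_L\eta$, with $C$ independent of $L$.
\end{lemma}

\begin{proof}
Let $f_i$ be $q_i$-atoms at $x_i$ at scale $t$. Using the kernel of $\Theta$, define
\[
  I:=\sum_{y\in\T^3}\Theta(y)\prod_{i=1}^3\Big(f_i(y_i)-\frac13\sum_{j=1}^3f_i(y_j)\Big)
  =\sum_\pi\prod_i\Big(\mathbf 1_{\pi(i)=i}-\frac13\Big)\,\Theta(F_1^\pi,F_2^\pi,F_3^\pi).
\]
Here $\pi$ runs over the maps of $\{1,2,3\}$ to itself and
$F_j^\pi=\prod_{\pi(i)=j}f_i$. By symmetry of $\Theta$, the bijections contribute
$\frac{8+6-2}{27}\Theta(f_1,f_2,f_3)$. In every other term some $F_j^\pi$ equals
$1$. We decompose the other two arguments at scale $s$, using \eqref{eq:algebra}
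and the exponent $2$ for the one that contains $f_1$. A pair of blocks $z,z'$
contributes only if $\diam\{x_i\}\leqslant|z-z'|+C\sqrt t$, and then
$w_t(x)\lesssim w_s(z,z')^{1/4}$. So these terms are at most $C_L\eta/w_t(x)$.

It remains to show $|I|\lesssim L^{-1/2}/w_t(x)$. Insert
$\prod_j\chi_{z_j}(y_j)$, $z\in\cN_s^3$, in the definition of $I$. Fix $z$, and let
$n=\lceil3+\diam\{z_j\}/\sqrt s\rceil$ and $D=\sB(z_1,n\sqrt s)$. The summand does
not change if we subtract from each $f_i$ its mean on $D$. We do so, and then
expand over $\pi$. By \eqref{eq:algebra} and Poincar\'e's inequality, the
contribution of $z$ is at most
\[
  Cw_s(z)^{-1}\prod_i n\,s^{1/2-1/q_i}\|\nabla f_i\|_{\ell^{q_i}(D)}
  =Cw_s(z)^{-1}n^3s^{1/2}\prod_i\|\nabla f_i\|_{\ell^{q_i}(D)} .
\]
It vanishes unless $D$ meets all three supports, and then
$w_t(x)\lesssim w_s(z)^{1/2}$. For given $n$ and $z_1$ there are $O(n^4)$ choices
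of $z_2,z_3$, and as $z_1$ varies the squares $D$ overlap $O(n^2)$ times. We apply
H\"older's inequality in $z_1$ and use
$\|\nabla f_i\|_{\ell^{q_i}}\leqslant t^{1/q_i-1/2}$. This gives
\[
  w_t(x)|I|\lesssim\sum_nn^9e^{-\sqrt n/2}\,s^{1/2}t^{-1/2}\lesssim L^{-1/2}.\qedhere
\]
\end{proof}

\subsection{A stochastic estimate}

Put $\varepsilon_t:=\sup_c\|V_t''(c)\|_t$ and $\tau_t:=\sup_c\|V_t'''(c)\|_t$. The
function $\theta\mapsto V_t''(c+\theta1)(g,1)$ is the derivative of an
$\omega$-periodic function, so it has a zero in every period. Its own derivative
is $V_t'''(g,1,1)$. Hence, for $2$-atoms $g$,
\begin{equation}\label{eq:mass}
  |V_t''(c)(g,1)|\lesssim\tau_t,\qquad\|\Pi_tV_t''(c)\|_t\lesssim\tau_t .
\end{equation}
Let $t=Ls$ and assume $\varepsilon_s\leqslant1/C_L$ for a large enough $C_L$. By
\eqref{eq:flow}, \eqref{eq:ito}, \eqref{eq:products} and continuity in $r$,
\begin{equation}\label{eq:rough}
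  \sup_c\|V_r''(c)\|_s\leqslant2\varepsilon_s,\qquad\sup_c\|V_r'''(c)\|_s\leqslant2\tau_s,
  \qquad s\leqslant r\leqslant t .
\end{equation}
The noise averages over many periods of $V_s$, and this provides the hypothesis of
Lemma~\ref{lem:contraction}.

\begin{lemma}\label{lem:average}
Let $R\geqslant1$ with $R\sqrt s\leqslant M/10$, and let $\Phi$ solve \eqref{eq:SDE}
with $\Phi_t=c$. For $f_1,f_2$ as in the hypothesis of Lemma~\ref{lem:contraction},
\[
  |\E V_s'''(\Phi_s)(f_1,f_2,1)|\lesssim_L(\varepsilon_s+R^{-1}+R\omega)\,\tau_s\,w_s(x_1,x_2)^{-1/2}.
\]
\end{lemma}

\begin{proof}
Put $G=V_s''(\cdot)(f_1,f_2)$ and $\tilde\tau=\tau_sw_s(x_1,x_2)^{-1/2}$. By
\eqref{eq:expand},
\[
  |(G',u)|\lesssim\tilde\tau\,[u],\qquad[u]:=\sum_{z\in\cN_s}w_s(x_1,z)^{-1/2}\|u\|_{s,z,4}.
\]
Let $\chi$ equal $1$ on $\sB(x_1,R\sqrt s)$ and vanish outside $\sB(x_1,2R\sqrt s)$,
with $|\nabla^j\chi|\lesssim s^{-j/2}$ for $j\leqslant2$. Put
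$k_r=s^{-1}(1+r\cL)\chi\,\mathbf 1_{[s,2s]}(r)$. Its norm $\varkappa$ in
$L^2(\dd r;\ell^2)$ is $O(R)$.

Write $\dd W=\dd W^\perp+\varkappa^{-1}Xk_r\dd r$, where $X$ is a standard normal
variable independent of $W^\perp$, and regard $\Phi_r$ as a function of $X$. For
$r\in[s,2s]$, the derivative $J_r=\varkappa\,\partial_X\Phi_r$ solves
\[
  J_r=\frac{2s-r}s\,\chi-\int_r^{2s}\dot C_{r'}V_{r'}''(\Phi_{r'})J_{r'}\dd r' .
\]
By \eqref{eq:smooth}, \eqref{eq:rough} and Gronwall's lemma,
$\sup_z\|J_s-\chi\|_{s,z,4}\lesssim_L\varepsilon_s$. Thus
$[J_s-1]\lesssim_L\eta:=\varepsilon_s+R^{-1}$. Gaussian integration by parts gives
\[
  \E(G'(\Phi_s),1)=\varkappa\,\E\big[X\big(G(\Phi_s(X))-G(\Phi_s(0))\big)\big]+O_L(\eta\tilde\tau).
\]
Now $[\Phi_s(X)-\Phi_s(0)-X/\varkappa]\lesssim_L\eta|X|/\varkappa$, and by periodicity
adding a constant to the argument changes $G$ by $O(\omega\tilde\tau)$. So the
difference inside the expectation is $O_L(\tilde\tau(\eta|X|/\varkappa+\omega))$,
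which proves the claim.
\end{proof}

\subsection{Bounds on $V_t$}

\begin{theorem}\label{thm:RG}
For every $\varepsilon>0$ there is $\omega_0>0$ such that, for
$\omega\leqslant\omega_0$, all large $M$ and $1\leqslant t\leqslant M$,
\[
  \sup_c\|V_t''(c)\|_t\leqslant\varepsilon,\qquad\sup_c\|V_t'''(c)\|_t\leqslant\varepsilon\,t^{-2/5}.
\]
\end{theorem}

\begin{proof}
The second derivative does not contract, so we also follow it as a quadratic
form. For $0\leqslant\vartheta\leqslant\frac12$ let
$\Gamma_t^\vartheta=\vartheta\cL(1-\vartheta\cL C_t)^{-1}$. Since
$0\leqslant\cL C_t\leqslant1$,
\[
  0\leqslant\Gamma_t^\vartheta\leqslant2\vartheta\cL,\qquad
  \partial_\vartheta\Gamma_t^\vartheta\geqslant\cL,\qquad
  \partial_t\Gamma^\vartheta=\Gamma^\vartheta\dot C\,\Gamma^\vartheta .
\]
Let $\vartheta_t$ be the least $\vartheta$ with
$\pm(V_t''-\Pi_tV_t'')(c)\leqslant\Gamma_t^\vartheta$ for all $c$. In the first three
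steps $t=Ls$, and $\varepsilon_s,\tau_s,\vartheta_s$ are small depending on $L$.

\emph{Step 1: the third derivative.} By \eqref{eq:flow}, \eqref{eq:ito},
\eqref{eq:products} and \eqref{eq:rough}, we have
$\|V_t'''(c)-\E V_s'''(\Phi_s)\|_t\lesssim_L\varepsilon_s\tau_s$.
Lemmas~\ref{lem:contraction} and \ref{lem:average} then give
\begin{equation}\label{eq:rec1}
  \tau_t\leqslant\big(CL^{-1/2}+C_L(\varepsilon_s+R^{-1}+R\omega)\big)\tau_s .
\end{equation}

\emph{Step 2: the quadratic form.} Let $A_r(c)$ solve
\[
  (\partial_r-\cG_r)A=-A\dot C_rA,\qquad A_s=V_s''-\Pi_sV_s'' .
\]
This is a semilinear parabolic system on the compact manifold
$(\R/\omega\Z)^\T$, so it has a smooth symmetric solution as long as that solution
stays bounded. As in \eqref{eq:rough}, it exists on $[s,t]$ and
$\|A_r\|_s\lesssim\varepsilon_s$. The difference $H=V''-A$ satisfies
$(\partial_r-\cG_r)H=-V''\dot CH-H\dot CA$. So \eqref{eq:mass} and
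\eqref{eq:products} give $\|H_t\|_t\lesssim_L\tau_s$.

Write $\Gamma_r=\Gamma_r^{\vartheta_s}$. By \eqref{eq:ito},
$A_t\leqslant\E A_s(\Phi_s)\leqslant\Gamma_s\leqslant\Gamma_t$. The matrix $P=A+\Gamma$
satisfies
\[
  (\partial_r-\cG_r)P=-S^\top P-PS,\qquad S=\tfrac12\dot C(A-\Gamma).
\]
By It\^o's formula $P_t(c)=\E[J_s^\top P_s(\Phi_s)J_s]\geqslant0$, where
$\partial_rJ_r=S_r(\Phi_r)J_r$ and $J_t$ is the identity. Hence
$\pm A_t\leqslant\Gamma_t$, and in particular $A_t(1,\cdot)=0$. Therefore
$V_t''-\Pi_tV_t''=A_t+(H_t-\Pi_tH_t)$, and Lemma~\ref{lem:neutral} gives
\begin{equation}\label{eq:rec2}
  \vartheta_t\leqslant\vartheta_s+C_L\tau_s .
\end{equation}

\emph{Step 3: the second derivative.} Let $f_1,f_2$ be $2$-atoms at scale $t$, at
points a distance $d$ apart. If $d\leqslant10\sqrt t$, the form bound and
\eqref{eq:mass} give $|V_t''(f_1,f_2)|\lesssim\vartheta_t+\tau_t$. If
$d>10\sqrt t$, then \eqref{eq:expand} at scale $s$ and \eqref{eq:rough} give
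\[
  |V_t''(f_1,f_2)|\lesssim\varepsilon_sL^3\exp\Big(-L^{1/4}\big(d/(2\sqrt t)\big)^{1/2}\Big).
\]
For large $L$ it follows that
\begin{equation}\label{eq:rec3}
  \varepsilon_t\leqslant\tfrac12\varepsilon_s+C(\vartheta_t+\tau_t).
\end{equation}

\emph{Step 4: the first scale.} Since $C_1\geqslant\frac19$, the function $e^{-V_1}$
is, up to a constant factor, the convolution of $\prod_xe^{-u(c(x))}$ with the
Gaussian measure of covariance $C_1-\frac1{10}$. By Poisson summation,
\[
  e^{-u(\theta)}=\sum_{j\in\Z}e^{-\pi^2j^2/(5\omega^2)}\cos(2\pi j\theta/\omega).
\]
Both $u''$ and $u'''$ tend to zero uniformly as $\omega\to0$. Interpolating the
covariance linearly gives \eqref{eq:flow} on a unit time interval, with
$\dot C=C_1-\frac1{10}$. This kernel satisfies \eqref{eq:products} with $s=1$. The
argument for \eqref{eq:rough} shows that $\varepsilon_1,\tau_1\to0$ as
$\omega\to0$. By Lemma~\ref{lem:neutral}, also $\vartheta_1\to0$.

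\emph{Step 5: induction.} Choose $L$, then $R$, then $\varepsilon_*$, so that the
factor in \eqref{eq:rec1} is at most $L^{-2/5}$ whenever
$\varepsilon_s,\omega\leqslant\varepsilon_*$. For small $\omega$, induction using
\eqref{eq:rec1}--\eqref{eq:rec3} gives
\[
  \tau_{L^k}\leqslant L^{-2k/5}\tau_1,\qquad
  \vartheta_{L^k}+\varepsilon_{L^k}\leqslant C_L(\varepsilon_1+\vartheta_1+\tau_1).
\]
These bounds preserve the smallness assumptions. The intermediate times are
covered by \eqref{eq:rough}.
\end{proof}

From now on $\varepsilon$ is smaller than finitely many absolute constants that
appear below, and $\omega\leqslant\omega_0$. The indicator of a point is a bounded
multiple of a $2$-atom, so $|V_t''(x,y)|\lesssim w_t(x,y)^{-1}$. By
\eqref{eq:moments}, for every $c$,
\begin{equation}\label{eq:cov}
  \Cov_{\mu_{t,c}}\leqslant2C_t,\qquad|\Cov_{\mu_{t,c}}(x,y)|\lesssim t^2w_t(x,y)^{-1}.
\end{equation}
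The first bound holds for all tilts of $\mu_{t,c}$. Hence, for $\theta\geqslant0$,
\begin{equation}\label{eq:tail}
  \mu_{t,c}\big(|\varphi(x)-\E_{\mu_{t,c}}\varphi(x)|>\theta\big)\leqslant2\exp\big(-\gamma\theta^2/\log(2+t)\big).
\end{equation}

\subsection{The renormalized temperature}\label{sec:stiffness}

The operator $Q_t:=V_t''(0)$ is a Fourier multiplier with the symmetries of the
lattice. We write $Q_t(p)$ for its symbol, and $\lambda=\lambda(p)$ for that of $\cL$.

\begin{proposition}\label{prop:stiffness}
There is $b=b(\omega)$ with $|b|\lesssim\varepsilon$ such that, for every $N$, one
can find $M\geqslant N^2$ with
\begin{equation}\label{eq:symbol}
  |Q_t(p)-\bar Q_t(p)|\lesssim t^{-1-\delta}(1+t\lambda)^{5/4},\qquad1\leqslant t\leqslant N^2 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\chi\geqslant0$ be a symmetric bump at the origin, of height $1$ and width
$\sqrt s$. Theorem~\ref{thm:RG} gives $|Q_s(p)|\lesssim\varepsilon(\lambda+1/s)$, and
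\eqref{eq:mass} gives $|Q_s(\chi,1)|\lesssim s^{-1/3}$. We have
\[
  \cos(p_1y_1)\cos(p_2y_2)=1-\tfrac12\big(p_1^2|y_1|^2+p_2^2|y_2|^2\big)+O(|p|^4|y|^4),
\]
and the gradient of the remainder is $O(|p|^4(1+|y|)^3)$. Apply $Q_s(\chi,\cdot)$
to both sides and use \eqref{eq:expand}. This gives
\begin{equation}\label{eq:taylor}
  Q_s(p)=b_s\lambda+O(s^{-4/3}+s\lambda^2),\qquad
  b_s:=-\frac{Q_s(\chi,|y_1|^2)}{2(\chi,1)}=O(\varepsilon),
\end{equation}
when $s\lambda$ is small. For other $p$, \eqref{eq:taylor} follows from the bound on
$|Q_s(p)|$.

Let $s\leqslant t\leqslant2s$ and start \eqref{eq:SDE} from $\Phi_t=0$. By
\eqref{eq:Cdot}, the stochastic integral has expected $\|\cdot\|_{s,z,4}$ norm
$O(\sqrt{\log(2+s)})$. Since $V_r'(0)=0$, \eqref{eq:smooth} and Gronwall's lemma
give the same bound for $\sup_z\E\|\Phi_r\|_{s,z,4}$, $r\in[s,t]$. Apply
\eqref{eq:ito} to $V''(\chi e^{-ip\cdot},e^{ip\cdot})$; both test functions have
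local norms $O(1+\sqrt{s\lambda})$. Replace every $V_r''(\Phi_r)$ by $Q_r$, using the
bound on $V_r'''$, and divide by $(\chi,1)\asymp s$. The result is
\begin{equation}\label{eq:riccati}
  Q_t(p)=Q_s(p)-\int_s^t\frac{Q_r(p)^2}{(1+r\lambda)^2}\dd r+O\big(s^{-1/3}(\lambda+1/s)\big).
\end{equation}

Comparing \eqref{eq:taylor} and \eqref{eq:riccati} at a momentum with
$\lambda\asymp s^{-7/6}$ gives $|b_t-b_s|\lesssim s^{-1/6}$. Summing dyadically,
$|b_s-b_M|\lesssim s^{-1/6}$ for $s\leqslant M$. Let $b$ be a limit point, as
$M\to\infty$, of the numbers $b_M$ computed on the torus of side $M$. Given $N$,
choose $M\geqslant N^2$ with $|b_M-b|\leqslant1/N$. By \eqref{eq:taylor}, the
difference $e_s=Q_s(p)-\bar Q_s(p)$ is then $O(s^{-4/3}+s\lambda^2)$ for
$s\leqslant N^2$.

The symbol of $\bar Q$ solves \eqref{eq:riccati} without error, and
$|Q_r(p)+\bar Q_r(p)|(1+r\lambda)^{-2}\lesssim\varepsilon/r$. The errors in
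\eqref{eq:riccati} over all dyadic intervals above $s$ add up to
$O(s^{-4/3}+s\lambda^2)$. By Gronwall's lemma,
$|e_t|\lesssim(t/s)^{C\varepsilon}(s^{-4/3}+s\lambda^2)$ for all $s\leqslant t$. With
$s=t^{6/7}$ we get $|e_t|\lesssim t^{-9/8}(1+t\lambda)^2$. Interpolating with
$|e_t|\lesssim t^{-1}(1+t\lambda)$ proves \eqref{eq:symbol}.
\end{proof}

We fix this $b$, put $a:=1+b$ and $\beta_*:=a\beta$, and regard $\Lambda$ as a
subset of the torus given by Proposition~\ref{prop:stiffness}. Functions on
$\Lambda$ are extended by zero. Taylor's formula at $0$, \eqref{eq:expand} and
\eqref{eq:symbol} give
\begin{align}
  |(V_t'(c)-Q_tc,f)|&\lesssim t^{-2/5}\sum_{z\in\cN_t^3}w_t(z)^{-1}
   \|f\|_{t,z_1,2}\|c\|_{t,z_2,4}\|c\|_{t,z_3,4},\label{eq:nonlin}\\
  |((Q_t-\bar Q_t)c,f)|&\lesssim t^{-1-\delta}\|(1+t\cL)^{1/2}c\|\,\|(1+t\cL)^{3/4}f\|.\label{eq:lin}
\end{align}

\begin{corollary}\label{cor:drift}
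Let $1\leqslant t\leqslant N^2$, $S\geqslant1$ and $y\in\T$. Suppose that
\[
  |c(z)-c(y)|+\sqrt t\,|\nabla c(z)|\leqslant S(1+|z-y|/\sqrt t)^2\quad\text{for all }z\in\T .
\]
Then $u=\dot C_t(V_t'(c)-\bar Q_tc)$ satisfies
$|u(y)|+\sqrt t\,|\nabla u(y)|\lesssim S^2t^{-1-\delta/2}$.
\end{corollary}

\begin{proof}
Subtracting a constant in $\omega\Z$ from $c$ does not change $u$, so we may assume
$|c(y)|\leqslant1$. Let $f$ be $\dot C_t(y,\cdot)$ or
$\sqrt t\,\nabla_y\dot C_t(y,\cdot)$. By \eqref{eq:Cdot}, the right side of
\eqref{eq:nonlin} is $O(S^2t^{-7/5})$.

For the linear term, cut $c$ off smoothly at distance $t^{1/2+\delta/10}$ from $y$.
The inner part has $\|(1+t\cL)^{1/2}\cdot\|\lesssim St^{1/2+3\delta/10}$, and
$\|(1+t\cL)^{3/4}f\|\lesssim t^{-1/2}$ by Plancherel. So \eqref{eq:lin} bounds its
contribution by $CSt^{-1-7\delta/10}$. The outer part contributes $O(St^{-2})$ by
\eqref{eq:expand}, because $\|Q_t\|_t+\|\bar Q_t\|_t\lesssim1$ by
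Theorem~\ref{thm:RG} and \eqref{eq:Qbar}.
\end{proof}

\subsection{From the torus to the box}

\begin{lemma}\label{lem:local}
Let $D\subset\T$ be a square of side $R\leqslant M/2$, and let $I\subset D$ be at
distance $d$ from $\partial D$. Let $A\geqslant1$, $\|\xi\|_\infty\leqslant A$ and
$1\leqslant t\leqslant M$. For every $c$, the total variation distance between the
marginals of $\mu^{D,\xi}_{t,c}$ and $\mu^\T_{t,c}$ on $I$ is at most
\[
  C_\omega A\,(tR)^4\exp\big(-(d/\sqrt t)^{1/2}\big).
\]
The same bound holds for the difference of their means at each point of $I$.
\end{lemma}

\begin{proof}
Let $\mu^\pm$ be the tilts of $\mu^\T_{t,c}$ by
$\exp(\pm\theta\sum_{x\in\partial D}\varphi(x))$, where $\theta=C(A+tR)$. Then
$\mu^-\preceq\mu^\T_{t,c}\preceq\mu^+$. By \eqref{eq:cov}, the means of $\mu^+$ and
$\mu^-$ differ on $I$ by at most $C\theta Rt^2\exp(-(d/\sqrt t)^{1/2})$.

The kernel $C_t$ is nonnegative and $C_t(x,x)\geqslant\frac15$. So by
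\eqref{eq:moments} and Lemma~\ref{lem:apriori}a), the mean of $\pm(\varphi-c)$ under
$\mu^\pm$ is at least $\theta/5-5t$ on $\partial D$. By \eqref{eq:tail}, the event
$\{\pm(\varphi-c)\geqslant A\text{ on }\partial D\}$ has $\mu^\pm$-probability at
least $1-e^{-2R}$ if $C$ is large. Let $\tilde\mu^\pm$ be $\mu^\pm$ conditioned on
this event. The conditioning costs $e^{-2R}$ in total variation. By
Cauchy--Schwarz it changes each mean by $O(te^{-R})$.

By the Markov property,
$\tilde\mu^-\preceq\mu^{D,\xi}_{t,c}\preceq\tilde\mu^+$ on $D$. This proves the claim
on the means. Under a monotone coupling of two $\omega\Z$-valued fields, the
probability that they differ at $x$ is at most $\omega^{-1}$ times the difference
of their means. Apply this to the pairs $(\mu^{D,\xi}_{t,c},\tilde\mu^+)$ and
$(\mu^\T_{t,c},\mu^+)$ and sum over $I$.
\end{proof}

By \eqref{eq:moments}, $V_t'(c)$ is obtained by applying the local operator
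$C_t^{-1}$ to the mean of $c-\varphi$. Take $D=\Lambda$ and $\xi=0$. For fixed
$\eta>0$ we conclude that, uniformly in $c$ and $t\geqslant1$,
\begin{equation}\label{eq:transfer}
  (V_t^\Lambda)'(c)(x)-(V_t^\T)'(c)(x)\ \text{ is negligible if $x\in\Lambda$ and }
  \dist(x,\partial\Lambda)\geqslant N^\eta\sqrt t .
\end{equation}
This says nothing at the largest scales. There we use the entropy bound
\eqref{eq:entropy} instead.

\begin{proposition}\label{prop:entropy}
Let $T:=N^{2-\kappa}$. On $\Lambda$, the total variation distance between the laws
of $K_T(\varphi+B_T)$ and $K_T(h+B_T)$ tends to $0$ as $N\to\infty$.
\end{proposition}

\begin{proof}
Let $\Phi_t=K_t(\varphi+B_t)$ and $E_t=V_t'(\Phi_t)-\bar Q_t\Phi_t$, all on
$\Lambda$. By Lemma~\ref{lem:apriori}b), $\Phi_t$ is sub-Gaussian with covariance
proxy $\cL^{-1}K_t$. Using the sine basis we get, for $t\geqslant1$,
\begin{equation}\label{eq:size}
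  \E(\Phi_t,C_t^{-1}\Phi_t)\lesssim\frac{N^2\log N}t,\qquad
  \E\big(|\Phi_t(x)|+\sqrt t\,|\nabla\Phi_t(x)|\big)^4\lesssim\log^2N .
\end{equation}
Put $s=N^{2-\delta/2}$ and $\ell=N^{1-\delta/8}$, so that
$N^{\delta/8}\sqrt s=\ell\leqslant\sqrt T$. Let $t\geqslant T$. By \eqref{eq:flow},
$V_r'(\Phi_r)$ is a martingale, and hence
$\E[\Phi_s\,|\,\Phi_t]=\Phi_t-(C_t-C_s)V_t'(\Phi_t)$. With \eqref{eq:Qbar} this gives
\[
  \tilde E_t:=\E[E_s\,|\,\Phi_t]=\frac{1+b\cL C_t}{1+b\cL C_s}\,E_t .
\]
The multiplier lies between $\frac12$ and $2$. It therefore suffices to bound
$(\tilde E_t,f)$ uniformly over $f=K_tg$ with $\|g\|\leqslant1$. Such $f$ satisfy
$\|\cL f\|\leqslant1/t$, $\|\nabla f\|\lesssim N/t$ and $\|f\|\lesssim N^2/t$. Let
$\zeta$ vanish within distance $\ell$ of $\partial\Lambda$ and equal $1$ beyond
distance $2\ell$, with $|\nabla^j\zeta|\lesssim\ell^{-j}$ for $j\leqslant2$.

\emph{The boundary part.} Apply the one-dimensional Sobolev inequality to the odd
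extension of $f$. It shows that the sum of $|\nabla f|^2$ over any row or column
is $O(N/t^2)$. With Poincar\'e's inequality in the boundary layer,
$f_\partial=(1-\zeta)f$ satisfies
$(f_\partial,C_t^{-1}f_\partial)\lesssim\ell N/t^2$. Lemma~\ref{lem:apriori}c) and
\eqref{eq:size} give
\[
  \E\sup_g|(\tilde E_t,f_\partial)|^2\lesssim\ell N^3t^{-3}\log N .
\]

\emph{The interior part.} By \eqref{eq:transfer} and \eqref{eq:images}, we may
compute $(E_s,\zeta f)$ with the torus versions of $V_s$ and $\bar Q_s$. The error
is a negligible multiple of $(1+\|\Phi_s\|)\|f\|$. We have
$\|(1+s\cL)(\zeta f)\|\lesssim N^2/t$. Thus \eqref{eq:nonlin}, H\"older's
inequality and \eqref{eq:lin} bound the torus expression by
\[
  C\,\frac{N^2}t\Big[s^{-9/10}\Big(\sum_{z\in\cN_s}\|\Phi_s\|_{s,z,4}^4\Big)^{1/2}
  +s^{-1/2-\delta}(\Phi_s,C_s^{-1}\Phi_s)^{1/2}\Big].
\]
The sum has $O(N^2/s)$ nonzero terms. By \eqref{eq:size} and Jensen's inequality,
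\[
  \E\sup_g|(\tilde E_t,\zeta f)|^2\lesssim s^{-2-2\delta}N^6t^{-2}\log^2N .
\]

Integrating over $t\geqslant T$, the right side of \eqref{eq:entropy} is at most
\[
  C\big(N^{-\delta/8+2\kappa}+N^{-3\delta+\delta^2+\kappa}\big)\log^2N\longrightarrow0 .
\]
Pinsker's inequality finishes the proof.
\end{proof}

\subsection{Construction of the coupling}

Start from the GFF $h$ and the Brownian motion $B$ on $\Lambda$. Let
$\cF_t=\sigma(h+B_r:r\geqslant t)$, and let $W$ be the Brownian motion that drives
$\bar\Phi$. Let $(\Phi_t)_{1\leqslant t\leqslant T}$ solve \eqref{eq:SDE} on $\Lambda$
with this $W$ and with $\Phi_T=\bar\Phi_T$. Given $(h,B)$, sample $\varphi$ from
$\mu^\Lambda_{1,\Phi_1}$.

By Section~\ref{sec:variational}, the law of $\varphi$ given $\cF_t$ is
$\mu^\Lambda_{t,\Phi_t}$ for $1\leqslant t\leqslant T$. By
Proposition~\ref{prop:entropy}, $\varphi/\omega$ can be changed on an event of
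probability $o(1)$ so as to have law $\nu_{\beta,N}$. It is therefore enough to
prove both theorems for $\sigma=\varphi/\omega$ and $\mathfrak h=h/\omega$. Note
that $m_N=\omega\mathfrak m_N$ and $\alpha\omega=\sqrt{8\pi\beta_*}$.

The difference $Z_t:=\Phi_t-\bar\Phi_t$ is a pure drift:
\begin{equation}\label{eq:Z}
  Z_t=-\int_t^T\dot C_r\big(V_r'(\bar\Phi_r+Z_r)-\bar Q_r\bar\Phi_r\big)\dd r .
\end{equation}
We bound it near the points where the Gaussian field is not too steep. The
martingale $h_t:=\E[h\,|\,\cF_t]=K_{at}(h+B_t)$ has independent increments, and
$h-h_t$ has covariance $(a\cL+1/t)^{-1}$. For $k\geqslant0$ define
\[
  X_k(x):=\sup_t\sup_y\frac{2^k|\nabla(h_t-h_{4^{k+1}})(y)|}{1+2^{-k}|y-x|},
\]
where $t\in[4^k,4^{k+1}]$, or $t\in[0,4]$ if $k=0$. This variable is independent of
$\cF_{4^{k+1}}$. By the sine basis, the Gaussian variables in the numerator have
variance $O(k+1)$. Doob's inequality in $t$ and a union bound in $y$ give
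\begin{equation}\label{eq:Xtail}
  \PP(X_k(x)>\theta)\lesssim4^k\exp\big(-\gamma\theta^2/(k+1)\big),\qquad\theta\geqslant k+1 .
\end{equation}
For $k\geqslant1$ put
\[
  \cR_k(x):=\{X_j(x)\leqslant j^5\text{ for all }j\geqslant k\}\in\cF_{4^k},\qquad
  |f|_{t,x}:=\sup_y\frac{|f(y)|+\sqrt t\,|\nabla f(y)|}{w_t(x,y)^{1/2}} .
\]
The norm $|f|_{t,x}$ is nondecreasing in $t$. Let $\Phi^{(k)}$ be the solution of
\eqref{eq:SDE} on $\Lambda$ that is driven by $W$ and starts from $\bar\Phi_{4^k}$ at
time $4^k$.

\begin{proposition}\label{prop:drift}
Let $x\in\Lambda^\circ$, $k\geqslant1$ and $4^k\leqslant T$. On $\cR_k(x)$,
\[
  |Z_t|_{t,x}\lesssim t^{-\delta/3}\quad(4^k\leqslant t\leqslant T),\qquad
  |\Phi_1-\Phi_1^{(k)}|_{1,x}\lesssim4^{-k\delta/4}.
\]
On the same event, for $t=4^k$ and $\theta\geqslant0$,
\begin{equation}\label{eq:fine}
  \PP\Big(|\varphi(x)-h_t(x)|\vee|h(x)-h_t(x)|>Ck^{11/2}+\theta\ \Big|\ \cF_t\Big)
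  \leqslant4e^{-\gamma\theta^2/k}+N^{-10}.
\end{equation}
\end{proposition}

\begin{proof}
Let $t\geqslant4^k$. Summing the increments of $h_t$ gives, on $\cR_k(x)$,
\begin{equation}\label{eq:slope}
  \sqrt t\,|\nabla h_t(y)|\lesssim(\log t)^5\,(1+|y-x|/\sqrt t)\quad\text{for all }y .
\end{equation}
We have $\bar\Phi_t=h_t+b(1-K_t^\Lambda)h_t$, and the odd extension of $h_t$ also
satisfies \eqref{eq:slope}. By \eqref{eq:K}, $\bar\Phi_t$ satisfies
\eqref{eq:slope} as well, and $|\bar\Phi_t(x)-h_t(x)|\lesssim(\log t)^5$.

In \eqref{eq:Z}, replace $\dot C$, $V$ and $\bar Q$ by their torus versions. By
Lemma~\ref{lem:apriori}a) and \eqref{eq:slope}, the change in the integrand is
everywhere bounded by a power of $N$. Since $\sqrt r\leqslant N^{1-\kappa/2}$, it is
negligible on $\sB(x,\frac12N^{1-\kappa/4})$, by \eqref{eq:transfer} and
\eqref{eq:images}. Outside that ball
$w_r(x,\cdot)\geqslant\exp(\gamma N^{\kappa/8})$. So the change is negligible in the
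norm $|\cdot|_{r,x}$.

On the torus, apply Corollary~\ref{cor:drift} at every $y$, with
$S=C(\log r)^5(1+|y-x|/\sqrt r)$. Using also Theorem~\ref{thm:RG},
\eqref{eq:expand} and \eqref{eq:smooth}, we obtain
\[
  |\dot C_r(V_r'(\bar\Phi_r)-\bar Q_r\bar\Phi_r)|_{r,x}\lesssim r^{-1-\delta/3},\qquad
  |\dot C_r(V_r'(c+f)-V_r'(c))|_{r,x}\lesssim\frac\varepsilon r|f|_{r,x}.
\]
Therefore
\[
  |Z_t|_{t,x}\lesssim\int_t^T\big(\varepsilon|Z_r|_{r,x}+r^{-\delta/3}\big)\frac{\dd r}r,
  \quad\text{and so}\quad
  |Z_t|_{t,x}\lesssim\int_t^T(r/t)^{C\varepsilon}r^{-\delta/3}\frac{\dd r}r .
\]
We require $C\varepsilon\leqslant\delta/12$, and the first bound follows. On $[1,4^k]$
the processes $\Phi$ and $\Phi^{(k)}$ solve the same equation. The same Lipschitz
bound gives
$|\Phi_1-\Phi_1^{(k)}|_{1,x}\lesssim4^{Ck\varepsilon}(|Z_{4^k}|_{4^k,x}+N^{-1})$,
which is the second bound.

Now let $t=4^k$, and let $n\in\omega\Z$ be closest to $\Phi_t(x)$. We have shown that
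$|\Phi_t-n|_{t,x}\lesssim k^5$. On the torus $V_t'(n)=0$, so \eqref{eq:expand} and
\eqref{eq:Cnorm} give $|C_tV_t'(\Phi_t)(x)|\lesssim k^{11/2}$. By
\eqref{eq:moments}, the mean of $\varphi(x)$ under $\mu^\T_{t,\Phi_t}$ is
$h_t(x)+O(k^{11/2})$. Then \eqref{eq:tail} and Lemma~\ref{lem:local} give
\eqref{eq:fine} for $\varphi$. Finally, $h(x)-h_t(x)$ is independent of $\cF_t$ and
is Gaussian with variance $O(k)$.
\end{proof}

\section{The coupling at the extremal points}\label{sec:local}

The event $\cR_k(x)$ fails at many points of $\Lambda$. We show that these are not
near-maximal, by a union bound restricted to the high points of $h_{4^k}$. We first
count those points. The device of adding independent noise is taken from
\cite{DRZ}.

\begin{lemma}\label{lem:level}
Let $\Omega_{A,k}\in\cF_{4^k}$ be the event that
\[
  \#\{x:h_{4^k}(x)\geqslant m_N-j\}\leqslant\exp(Aj^{3/2})\quad\text{for all integers }j\geqslant1 .
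\]
Then $\inf_N\PP(\bigcap_k\Omega_{A,k})\to1$ as $A\to\infty$.
\end{lemma}

\begin{proof}
Let $(g(x))_{x\in\Lambda}$ be independent standard normal variables, and put
$\Psi_j(f)=\E_g(\max(f+\sqrt j\,g)-m_N)_+$.

The increments of $h$ satisfy $\E(h(x)-h(y))^2\leqslant(\pi a)^{-1}\log|x-y|+C$ for
$x\neq y$. In the middle half of the square the matching lower bound holds, with
$-C$. Take an integer $J\asymp e^{Cj}$. Compare $h+\sqrt j\,g$ with the GFF in the
square of side $4JN$, evaluated at the points $Jx+(JN,JN)$. The Sudakov--Fernique
inequality and Theorem~\ref{thm:gff} give
$\E\max(h+\sqrt j\,g)\leqslant m_N+Cj$. Evaluating at the maximizer of $h$ shows that
the negative part of $\max(h+\sqrt j\,g)-m_N$ has mean $O(\sqrt j)$. Hence
$\E\Psi_j(h)\lesssim j$.

The function $\Psi_j$ is convex, so Doob's inequality gives
\[
  \PP\Big(\sup_k\Psi_j(h_{4^k})>A'j^{5/4}\Big)\lesssim j^{-1/4}/A' .
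\]
This is summable over dyadic $j$. If $f\geqslant m_N-j$ at $n$ points, then
$\Psi_j(f)\geqslant\gamma\sqrt{j\log n}-j$. The claim follows for dyadic $j$, and then
for all $j$ by monotonicity.
\end{proof}

\begin{proposition}\label{prop:high}
Let $u,\eta>0$. There are $k_0$ and $v$ such that, for all large $N$, the following
holds with probability at least $1-\eta$. Every $x$ with
$\varphi(x)\vee h(x)\geqslant m_N-u$ lies in $\Lambda^\circ$, the event $\cR_{k_0}(x)$
occurs, and
\[
  |\varphi(x)-h(x)|\leqslant v,\qquad\max_{j<k_0}X_j(x)\leqslant v .
\]
\end{proposition}

\begin{proof}
Call such points high. We have $\cL^{-1}(x,x)\leqslant\frac1{2\pi}\log N+C$. By
Lemma~\ref{lem:apriori}b), the DG exceeds $m_N-u$ at a given point with probability
at most $N^{-2/a+o(1)}$. For $h$ the bound is $N^{-2+o(1)}$. The set
$\Lambda\setminus\Lambda^\circ$ has $O(N^{2-\kappa/4})$ points, and
$2-2/a<\kappa/4$ for small $\varepsilon$. So with probability $1-o(1)$ it contains no
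high point.

Let $k_1$ be the largest integer with $4^{k_1}\leqslant T$. By \eqref{eq:Xtail}, with
probability $1-o(1)$ the event $\cR_{k_1}(x)$ occurs for all $x$. Choose $A$ so that
$\PP(\bigcap_k\Omega_{A,k})\geqslant1-\eta/4$.

Let $1\leqslant k\leqslant k_1$. Let $\mathcal E(x)$, $x\in\Lambda^\circ$, be events with
$\PP(\mathcal E(x)\,|\,\cF_{4^k})\leqslant\mathsf p$ on $\cR_k(x)$. We condition on
$\cF_{4^k}$ and group the points according to the least $j\geqslant1$ with
$h_{4^k}(x)\geqslant m_N-j$. Cauchy--Schwarz and \eqref{eq:fine} give
\begin{align}
  &\PP\big(\Omega_{A,k}\text{ occurs, and }\cR_k(x)\cap\mathcal E(x)
   \text{ occurs for some high }x\in\Lambda^\circ\big)\notag\\
  &\quad\leqslant2\sqrt{\mathsf p}\sum_{j\geqslant1}\exp\Big(Aj^{3/2}
   -\frac\gamma k\big(j-1-u-Ck^{11/2}\big)_+^2\Big)+N^{-3}\notag\\
  &\quad\leqslant\sqrt{\mathsf p}\,\exp\big(C_{A,u}k^{33/4}\big)+N^{-3}.\label{eq:union}
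\end{align}

First take $\mathcal E(x)=\{X_{k-1}(x)>(k-1)^5\}$. By \eqref{eq:Xtail} we may take
$\mathsf p=Ce^{-\gamma k^9}$. Suppose that $\cR_{k_1}(x)$ occurs and $\cR_{k_0}(x)$ does
not. Then $\cR_k(x)\cap\mathcal E(x)$ occurs for some $k\in(k_0,k_1]$. Since $33/4<9$,
the sum of \eqref{eq:union} over these $k$ is at most $\eta/4+o(1)$ if $k_0$ is
large.

Now take $k=k_0$ and
$\mathcal E(x)=\{|\varphi(x)-h(x)|\vee\max_{j<k_0}X_j(x)>v\}$. By \eqref{eq:Xtail} and
\eqref{eq:fine}, $\mathsf p$ is arbitrarily small for large $v$ and $N$. One more
application of \eqref{eq:union} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:coupling}]
By \eqref{eq:Xtail}, $\PP(\cR_k(x))\to1$ as $k\to\infty$, uniformly in $x$ and $N$. The
first claim then follows from \eqref{eq:fine}. The second is contained in
Proposition~\ref{prop:high}.
\end{proof}

\section{Limit law of the maximum}\label{sec:limit}

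\subsection{Approximation by infinite-volume measures}

Lemma~\ref{lem:local} compares any two squares with a common large torus. So for
$c\in\R^{\Z^2}$ and centered squares $D\uparrow\Z^2$, the limits
\[
  \mu^\infty_{t,c}:=\lim\mu^D_{t,c},\qquad F_t(c)(x):=\lim(V_t^D)'(c)(x)
\]
exist. The first holds in total variation on finite sets. Both are uniform in $c$
and in bounded $t\geqslant1$. The limits are therefore continuous in $c$ for the
product topology, and they commute with translations of $\Z^2$. Adding an element
of $(\omega\Z)^{\Z^2}$ to $c$ shifts $\mu^\infty_{t,c}$ and leaves $F_t(c)$ unchanged.
Since $(\R/\omega\Z)^{\Z^2}$ is compact, the continuity is uniform.
Lemma~\ref{lem:apriori}a) and Theorem~\ref{thm:RG} give
\begin{equation}\label{eq:F}
  \|F_t(c)\|_\infty\leqslant5\omega,\qquad\|F_t(c)-F_t(\tilde c)\|_\infty\lesssim t\,\|c-\tilde c\|_\infty .
\end{equation}
Put $g_\rho(c):=\mu^\infty_{1,c}(\max_{\sB(0,\rho)}\varphi>0)$.

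\begin{lemma}\label{lem:product}
Fix $j$ and $\rho$. Uniformly in $c$, in $n\in\omega\Z$, and in points
$x_1,\dots,x_j\in\Lambda^\circ$ at mutual distances at least $\sqrt N$,
\[
  \mu^\Lambda_{1,c}\Big(\varphi\leqslant n\text{ on }\bigcup_i\sB(x_i,\rho)\Big)
  =\prod_i\big(1-g_\rho(c(x_i+\cdot)-n)\big)+o(1).
\]
\end{lemma}

\begin{proof}
Let $D_i=\sB(x_i,\sqrt N/3)$. By \eqref{eq:moments}, \eqref{eq:tail} and
Lemma~\ref{lem:local}, with probability $1-o(1)$ we have $|\varphi-c|\leqslant N$ on all
$\partial D_i$. Given the field outside the $D_i$, its restrictions to them are
independent with laws $\mu^{D_i,\xi_i}_{1,c}$. Apply Lemma~\ref{lem:local} to each of
these with $A=N$.
\end{proof}

\subsection{Removal of the approximations}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:gff} and Proposition~\ref{prop:high}, $\max\varphi-m_N$ is tight.
Consider any sequence $N\to\infty$ and levels $n=n_N\in\omega\Z$ with
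$n-m_N\to y\in\R$. Let $\mathcal X$ be the set of peaks with $h(x)\geqslant n-v$, and put
\[
  P_N(v,\rho,k):=\E\prod_{x\in\mathcal X}\Big(1-g_\rho\big(\Phi^{(k)}_1(x+\cdot)-n\big)\Big).
\]

\emph{Step 1: reduction to the peaks.} Given $\eta,y_0>0$, we claim that there are
$v,\rho,k$ such that, for every such sequence with $|y|\leqslant y_0$,
\begin{equation}\label{eq:approx}
  \limsup_N|\PP(\max\varphi\leqslant n)-P_N(v,\rho,k)|\leqslant\eta .
\end{equation}
Each of the following statements holds outside an event of arbitrarily small
probability.

By Proposition~\ref{prop:high}, $\{\varphi>n\}\subset\{h\geqslant n-v\}$ for large $v$. By
Theorem~\ref{thm:gff}, for large $\rho$ the set $\{h\geqslant n-v\}$ splits into a bounded
number of clusters of diameter at most $\rho$, at mutual distances at least $N/\rho$.
The top of each cluster is a peak. Hence $\max\varphi\leqslant n$ if and only if
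$\varphi\leqslant n$ on $\bigcup_{x\in\mathcal X}\sB(x,\rho)$.

Apply Proposition~\ref{prop:high} again, with $u=v+y_0+1$. It shows that
$\mathcal X\subset\Lambda^\circ$, and that $\cR_k(x)$ occurs for all $x\in\mathcal X$ and all
large $k$. We condition on $(h,B)$ and use Lemma~\ref{lem:product} with $c=\Phi_1$.
Finally we replace $\Phi_1$ by $\Phi_1^{(k)}$ with $k$ large, using
Proposition~\ref{prop:drift} and the uniform continuity of $g_\rho$. This proves
\eqref{eq:approx}.

\emph{Step 2: the limit of $P_N$.} Fix $v,\rho,k$ and put $t=4^k$. To each
$x\in\mathcal X$ attach the mark
\[
  Y_r:=(h+B_r)(x+\cdot)-n,\qquad0\leqslant r\leqslant t .
\]
Since $B$ is independent of $h$ and the peaks are far apart, Theorem~\ref{thm:gff}
shows that the marks converge in law to a Poisson process of paths
$s-\varsigma+B_r$. Its intensity in the variables $(s,\varsigma,B)$ is
\[
  \mathsf Z\,e^{-\alpha y}\,\alpha e^{-\alpha s}\mathbf 1_{s\geqslant-v}\,\dd s\otimes\pi_a\otimes\mathsf W,
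\]
where $\mathsf W$ is the law of independent Brownian motions indexed by $\Z^2$. By the
bounds on $X_j(x)$ in Proposition~\ref{prop:high}, the quantities
$\sup_{r,z}|Y_r(z)|/(1+|z|)^2$ are tight. Pass to a subsequence and use Skorokhod's
representation. We may then assume that each mark converges at every $z$,
uniformly in $r$, with a uniform quadratic bound, and that $\mathcal X\subset\Lambda^\circ$.

Write $\Phi^{(k)}=\Xi+U$, where, with all operators on $\Lambda$,
\[
  \Xi_r=\bar\Phi_r+\int_r^t\dot C_{r'}\bar Q_{r'}\bar\Phi_{r'}\dd r',\qquad
  U_r=-\int_r^t\dot C_{r'}V_{r'}'(\Xi_{r'}+U_{r'})\dd r' .
\]
By the exponential decay of the kernels and \eqref{eq:images}, $\Xi_r(x+\cdot)-n$
converges pointwise. Its limit $\Xi_r^\infty$ is given by the same formula on $\Z^2$,
with $\bar\Phi_r$ replaced by $K_r$ applied to the limiting mark.

By Lemma~\ref{lem:apriori}a), $U$ is bounded and Lipschitz in $r$, uniformly in $N$. By
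Lemma~\ref{lem:local} and the continuity and periodicity of $F$, every pointwise limit
point of $U(x+\cdot)$ solves
\[
  U_r=-\int_r^t\dot C_{r'}F_{r'}(\Xi^\infty_{r'}+U_{r'})\dd r'\qquad\text{on }\Z^2 .
\]
By \eqref{eq:F} this equation has only one bounded solution. So
$\Phi_1^{(k)}(x+\cdot)-n$ converges pointwise to $\mathcal S_k(Y)$, where $Y$ is the
limiting mark and the map $\mathcal S_k$ does not depend on the sequence. The Laplace
functional of the Poisson process gives
\begin{gather*}
  \lim_NP_N(v,\rho,k)=\E\exp\big(-c(v,\rho,k)\,\mathsf Z\,e^{-\alpha y}\big),\\
  c(v,\rho,k):=\int_{-v}^\infty\alpha e^{-\alpha s}\,
  \E_{\pi_a\otimes\mathsf W}\,g_\rho\big(\mathcal S_k(s-\varsigma+B)\big)\dd s .
\end{gather*}
The constant $c(v,\rho,k)$ depends neither on $y$ nor on the sequence.

\emph{Step 3: conclusion.} Choose the parameters in \eqref{eq:approx} for $\eta=1/j$ and
$y_0=j$. Let $c_*\in[0,\infty]$ be a limit point of the corresponding constants as
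$j\to\infty$. Then, for every sequence with $n-m_N\to y\in\R$,
\[
  \PP(\max\varphi\leqslant n)\longrightarrow\E\exp\big(-c_*\mathsf Z\,e^{-\alpha y}\big).
\]
Arbitrarily large positive and negative values of $y$ occur, so tightness of
$\max\varphi-m_N$ excludes $c_*=0$ and $c_*=\infty$. By compactness, the convergence is
uniform for $n-m_N$ in bounded sets. By tightness it is uniform in all $n\in\omega\Z$.
Dividing by $\omega$ gives the statement of the theorem. Finally
$|\beta_*/\beta-1|=|b|\lesssim\varepsilon$, and $\varepsilon$ may be taken arbitrarily small
as $\beta\to0$.
\end{proof}

\appendix
\section{Kernels and local norms}\label{app}

We have $K_t=\int_0^\infty e^{-u}e^{-ut\cL}\dd u$ and
$\dot C_t=\int_0^\infty ue^{-u}e^{-ut\cL}\dd u$. The heat kernel of $\Z^2$ satisfies the
standard bounds
\[
  |\nabla^je^{-u\cL}(z)|\lesssim(1+u)^{-1-j/2}\exp\Big(-\gamma\min\Big(\frac{|z|^2}{1+u},|z|\Big)\Big),
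  \qquad j\leqslant2 .
\]
Integrating in $u$ gives the following for $t\geqslant1$ on $\Z^2$. By periodization the
same bounds hold on $\T$ for $t\leqslant M^2$.
\begin{gather}
  \sum_zK_t(z)e^{\gamma|z|/\sqrt t}\lesssim1,\qquad\tfrac15\leqslant C_t(0)\lesssim\log(2+t),\label{eq:K}\\
  |\nabla^j\dot C_t(z)|\lesssim t^{-1-j/2}e^{-\gamma|z|/\sqrt t}
  \Big(1+\mathbf 1_{j=2}\log_+\frac{\sqrt t}{1+|z|}\Big),\qquad j\leqslant2 .\label{eq:Cdot}
\end{gather}
The logarithm in \eqref{eq:Cdot} has bounded $\ell^4$ average on $\sB(0,2\sqrt t)$.
Likewise $C_t(z)+\sqrt t\,|\nabla C_t(z)|\lesssim e^{-\gamma|z|/\sqrt t}$ for
$|z|\geqslant\sqrt t$. Since $\|\nabla C_t(x,\cdot)\|^2+t^{-1}\|C_t(x,\cdot)\|^2=C_t(0)$, it
follows that
\begin{equation}\label{eq:Cnorm}
  \sum_{z\in\cN_t}w_t(x,z)\,\|C_t(x,\cdot)\|_{t,z,2}\lesssim\sqrt{\log(2+t)} .
\end{equation}

On $\Lambda$, the operator $\cL$ is diagonal in the basis
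$\frac2N\sin(p_1x_1)\sin(p_2x_2)$, where $p\in\frac\pi N\{1,\dots,N-1\}^2$. A function of
$\cL$ acts as the corresponding convolution on $\Z^2$ applied to the odd $2N$-periodic
extension. Hence, for $A_t\in\{K_t,\dot C_t,\bar Q_t,\dot C_t\bar Q_t\}$ and
$1\leqslant t\leqslant N^2$,
\begin{equation}\label{eq:images}
  \sum_y|A_t^\Lambda(x,y)-A_t(x,y)|\lesssim e^{-\gamma\dist(x,\partial\Lambda)/\sqrt t},\qquad x\in\Lambda,
\end{equation}
where the second kernel is that of $\Z^2$ or of $\T$.

In two dimensions, the Sobolev inequalities bound the supremum of $f$ on
$\sB(x,2\sqrt t)$ by $C\|f\|_{t,x,4}$, and its $\ell^4$ average by $C\|f\|_{t,x,2}$.
Consequently
\begin{equation}\label{eq:algebra}
  \|fg\|_{t,x,q}\lesssim\|f\|_{t,x,q}\|g\|_{t,x,4},\qquad q\in\{2,4\}.
\end{equation}
Finally, $\sqrt u+\sqrt v\geqslant\sqrt{u+v}+\frac12\sqrt{u\wedge v}$ gives
\begin{equation}\label{eq:conv}
  \sum_{z\in\cN_t}w_t(x_1,z)^{-1}w_t(z,x_2,x_3)^{-1}\lesssim w_t(x_1,x_2,x_3)^{-1}.
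\end{equation}

\end{document}
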